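\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\supp}{supp}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Local flexibility of Hofer's metric and of symplectic quasi-states in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In every sufficiently large dimension, the Hamiltonian diffeomorphisms of a ball with zero Calabi invariant form a Hofer-bounded set in a fixed larger ball. It follows that Hofer's norm is not $C^0$-lower semi-continuous, that the Weyl law known on surfaces has no analogue in these dimensions, and that invariant symplectic quasi-states are linear on small balls. The geometric reason is that a fixed ball contains arbitrarily many disjoint Hamiltonian images of a cylindrical hypersurface, and hence of a monotone product torus.
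\end{abstract}

\noindent{\bf MSC classes:} 53Dxx, 37Jxx

\noindent{\bf Keywords:} Hofer's metric, quasi-state, Calabi invariant, Poisson brackets, Lagrangian packing

\tableofcontents

\section{Introduction and main results}

\subsection{Rigidity at small scales}

Buhovsky, Entov and Polterovich \cite{BEP} start from the $C^0$-lower semi-continuity of $\|\{F,G\}\|$ and extract from it invariants of collections of sets. Their lower bounds come from symplectic quasi-states and from pseudo-holomorphic curves. In both approaches dimension two is exceptional. On surfaces area alone produces rigidity, while in higher dimensions their quasi-states all come from Floer theory of the ambient manifold.

This gap has since widened. Surfaces carry $C^0$-continuous, Hofer-Lipschitz spectral invariants which see arbitrarily small discs, and which recover the Calabi invariant in the limit. The last property is known as the {\it Weyl law}. Such invariants led to the proof of the simplicity conjecture \cite{CHS,CHMSS1}, and to Hofer flats and Lagrangian packing obstructions \cite{PS}. A central problem of function theory on symplectic manifolds is whether anything similar exists in higher dimensions. We show that in large dimensions the answer is negative.

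Write $\Ham(M)$ for the group of compactly supported Hamiltonian diffeomorphisms of $(M^{2n},\omega)$. Hofer's norm is
$$\|\phi\|_M=\inf\int_0^1\max|H_t|\,dt,$$
where $H$ runs over the Hamiltonians on $M$ generating $\phi$. Let $B(a)=\{\pi|z|^2<a\}\subset\C^n$. The Calabi homomorphism on $\Ham(B(a))$ is given by $\Cal(\phi)=\int_0^1\int H_t\,\omega^n\,dt$.

\begin{thm}\label{thm-main}
There is $n_0$ such that for every $n\geq n_0$ there is a constant $C=C(n)$ with the following property. For all $a>0$ and all $\phi\in\Ham(B(a))$ with $\Cal(\phi)=0$,
$$\|\phi\|_{B(Ca)}\leq Ca.$$
\end{thm}

The closest earlier result is due to Sikorav \cite{Sik}, who proved such a bound with $\C^n$ in place of $B(Ca)$. His argument needs infinite volume. In a bounded domain it only divides the linear growth of the norm along a flow by a fixed number. Some enlargement of the ball is necessary, because of the Calabi quasi-morphisms of \cite{BiEP}. For $n=1$ the statement is false for every $C$, by the Weyl law \cite{CHMSS1}.

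The number $n_0$ depends on the length of one relation in the group of area-preserving maps of a disc, and we have not computed it. {\bf For the rest of the introduction $n\geq n_0$.}

\subsection{Applications to $C^0$-symplectic topology}

Is Hofer's norm, like the norm of the Poisson bracket, lower semi-continuous in the uniform topology? This question goes back to Le Roux \cite{LeR}, who stated it for surfaces.

\begin{cor}\label{cor-lsc}
Let $M^{2n}$ be a ball, $\C P^n$, or a closed symplectic manifold with $\pi_2(M)=0$. For every $\epsilon>0$, the $C^0$-closure in $\Ham(M)$ of the set $\{\|\phi\|_M\leq\epsilon\}$ is Hofer-unbounded. In particular, Hofer's norm is not $C^0$-lower semi-continuous.
\end{cor}

\begin{cor}\label{cor-weyl}
Let $B\subset\C^n$ be a ball.
\begin{itemize}
\item[(i)] No sequence of $C^0$-continuous, uniformly Hofer-Lipschitz functions on $\Ham(B)$ converges pointwise to $\Cal$.
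\item[(ii)] There is a continuous Hamiltonian on $B$, in the sense of Oh and M\"uller \cite{OM}, with integral $1$ and with time-one map equal to the identity. Thus the formula for $\Cal$ does not define an invariant of Hamiltonian homeomorphisms.
\end{itemize}
\end{cor}

Both statements are opposite to what holds for the disc \cite{CHMSS1}.

\subsection{Applications to quasi-states and quasi-morphisms}

A {\it symplectic quasi-state} on a closed manifold $M$ is a monotone functional $\zeta:C(M)\to\R$ with $\zeta(1)=1$ which is linear on Poisson-commutative subspaces \cite{EP2}. The Floer-theoretic quasi-states used in \cite{BEP} are $\Ham(M)$-invariant and vanish on small balls. By the next result, no other construction of an invariant quasi-state can produce non-linearity there.

\begin{cor}\label{cor-qs}
After increasing $C(n)$, the following holds whenever $B(Ca)$ is symplectically embedded in $M^{2n}$.
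\begin{itemize}
\item[(i)] If $M$ is closed, every $\Ham(M)$-invariant symplectic quasi-state is a constant multiple of $\int F\omega^n$ on functions $F$ supported in $B(a)$.
\item[(ii)] Every Hofer-Lipschitz homogeneous quasi-morphism on $\Ham(M)$ is a constant multiple of $\Cal$ on $\Ham(B(a))$.
\end{itemize}
\end{cor}

\subsection{Packing by hypersurfaces}

Call a compact set $X\subset M$ {\it $k$-displaceable in $M$} if for some $\sigma\in\Ham(M)$ the sets $X,\sigma X,\ldots,\sigma^{k-1}X$ are pairwise disjoint. Put $I=[-1,1]$. All the results above follow from the next one.

\begin{thm}\label{thm-pack}
For $n\geq n_0$ there is a ball $B\subset\C^n$ with the following property. For every finite union $\Gamma\subset I^2$ of segments and circles, the set $\Gamma\times I^{2n-2}$ is $k$-displaceable in $B$ for every $k$.
\end{thm}

In particular, a fixed ball contains arbitrarily many pairwise disjoint Hamiltonian images of the monotone torus $S^1(a)\times\cdots\times S^1(a)$. Unbounded packings were known for product tori with incommensurable areas, as a consequence of Chekanov's classification \cite{Che}; see \cite{Bre,BS}. That mechanism produces nearby parallel tori and does not apply in the monotone case. For other forms of high-dimensional flexibility of embeddings see \cite{Guth,OAI}.

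Here is the idea of the proof. By duality, an obstruction is a measure in action coordinates which is superadditive under certain symplectic embeddings. The model to be excluded is the count of lattice points. A disc of area $s$ contains fewer than $s$ lattice circles, with a certain mean deficit $\eta$. Embedding several twisted disc bundles into one, we show that the failure of additivity of the count along the fiber is at most a fixed multiple of $\eta$. On a two-dimensional fiber this failure is at least another fixed multiple of $\eta$. The lower bound is an elementary form of the Ruelle term in the two-term Weyl law \cite{Hut,CHMSS2}. On a product of $m$ discs the failures add up, while the upper bound stays the same. So $\eta=0$ for large $m$. This gives a version of the Poisson bracket inequality of \cite{EPZ,BEP} with constant zero, from which flexibility follows.

\medskip\noindent{\bf Organization of the paper.} Section~\ref{sec-prel} introduces a one-sided Hofer norm and the embeddings we need. Section~\ref{sec-deficit} contains the duality argument. Theorem~\ref{thm-pack} is proved in Section~\ref{sec-pack}, and the remaining results in Section~\ref{sec-hofer}. Section~\ref{sec-disc} lists open questions.

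\section{Preliminaries}\label{sec-prel}

\subsection{Definitions and notations}

On $\C$ we use coordinates $s=\pi|z|^2$ and $\theta\in\R/\Z$, with $\omega=ds\wedge d\theta$. Hamilton's equations are $\dot s=-H_\theta$, $\dot\theta=H_s$. Put $D(a)=\{s<a\}$. A function on $\C^n$ is {\it toric} if it is a smooth function of the actions $\pi|z_j|^2$. We write $\phi_H=(\phi_H^t)_{t\in[0,1]}$ for the path generated by $H$, and $[f,g]=fgf^{-1}g^{-1}$.

We freely cut off Hamiltonian isotopies outside a neighborhood of the trace of a compact set. We also use three classical facts on an open disc $D$.
\begin{itemize}
\item A symplectic embedding of a smaller closed disc into $D$ extends to an element of $\Ham(D)$.
\item The group $\Ham(D)$ is contractible, by Smale's theorem \cite{Sm} and Moser's argument.
\item The kernel of $\Cal$ in $\Ham(D)$ is a simple group, by Banyaga's theorem \cite{Ban}.
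\end{itemize}

\subsection{The height of a path}

Fix balls $U\subset V\subset\C^n$ and a Hamiltonian isotopy $\varsigma_\lambda$ of $V$ with $\varsigma_1U\cap U=\emptyset$. Let $e$ bound the absolute value of its Hamiltonian.

Smooth paths $f=(f_t)$ in $\Ham(V)$ with $f_0=\id$ form a group under pointwise multiplication. A {\it filling} of $f$ is a smooth family $f_{t,\lambda}\in\Ham(V)$, $(t,\lambda)\in[0,1]^2$, with a common compact support, such that
$$f_{t,1}=f_t,\qquad f_{t,0}=f_{0,\lambda}=\id.$$
Let $K_{t,\lambda}$ be the compactly supported Hamiltonian of $\lambda\mapsto f_{t,\lambda}$. The {\it height} of $f$ is
$$h(f)=\inf_{\text{fillings}}\ \max_{t,\lambda,V}K_{t,\lambda}\ \geq 0.$$

\begin{lemma}\label{lem-height}
\begin{itemize}
\item[(i)] $h(fg)\leq h(f)+h(g)$ and $h(gfg^{-1})=h(f)$.
\item[(ii)] $h(\phi_u\phi_w^{-1})\leq\max(u-w)$ for $u,w\in C_c^\infty(V)$.
\item[(iii)] $h([f,\psi]^{\pm1})\leq4e$ if $f$ is a path in $\Ham(U)$ and $\psi\in\Ham(U)$.
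\end{itemize}
\end{lemma}

\begin{proof}
For (i), multiply or conjugate the fillings. For (ii), the path $f=\phi_w^{-1}\phi_u$ is generated by $(u-w)\circ\phi_w^t$, and we use the filling $f_{\lambda t}$. For (iii), the map $\varsigma_1f_t^{-1}\varsigma_1^{-1}$ commutes with $f_t$ and $\psi$. Hence $[[f_t,\varsigma_\lambda],\psi]$ is a filling of $[f,\psi]$. It is a product of four conjugates of $\varsigma_\lambda^{\pm1}$.
\end{proof}

For $w\in C_c^\infty(U)$ put
$$\hat h(w)=\sup_{T>0}h(\phi_{Tw})\in[0,\infty].$$
By the lemma, $\hat h$ is subadditive on commuting functions, is lower semi-continuous in the uniform norm, and vanishes on non-positive functions. It does not change when $w$ is multiplied by a positive constant.

Given two lists of functions in $C_c^\infty(U)$, write
$$(u_1,\ldots,u_k)\prec(w_1,\ldots,w_l)$$
if the following holds for every $\epsilon>0$. There are functions $u_i'$ and $w_j'$, each obtained from $u_i$ or $w_j$ by composing with some element of $\Ham(U)$, such that the $u_i'$ pairwise commute, the $w'_j$ pairwise commute, and $\sum u_i'\leq\sum w_j'+\epsilon$.

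Replacing a factor of a product by its conjugate changes the product by a conjugate of one commutator. So Lemma~\ref{lem-height} shows that this relation implies
\begin{equation}\label{eq-dom}
h\big(\phi_{Tu_1}\cdots\phi_{Tu_k}(\phi_{Tw_1}\cdots\phi_{Tw_l})^{-1}\big)\leq4e(k+l)\qquad\text{for all }T>0.
\end{equation}
If all the $u_i$ and $w_j$ are toric, this says that $\hat h(\sum u_i-\sum w_j)\leq4e(k+l)$.

\subsection{Embedding several disc bundles into one}

Put $\tau=-\theta\bmod1\in[0,1)$.

\begin{lemma}\label{lem-slit}
Let $A,\epsilon>0$ and let $\ell$ be a positive integer. There are symplectic embeddings $\iota_1,\ldots,\iota_\ell:\overline{D(A)}\to\C$ with disjoint images such that at every point either $s\circ\iota_j\leq\ell\epsilon$, or
$$s\circ\iota_j\leq\ell(s+\epsilon)\quad\text{and}\quad\tau\circ\iota_j=(\tau+j-1)/\ell.$$
\end{lemma}

\begin{proof}
Choose a function $g$ on the circle with $-g'\leq\epsilon/4$ and $g'(0)>A$. Multiply $g(\theta)$ by a function of $s$ which vanishes near $0$ and equals $1$ for $s\geq\epsilon/4$, and take the time-one map.

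Outside $D(\epsilon/4)$ the flow preserves $\theta$ and increases $s$ at rate at most $\epsilon/4$. Thus an orbit which meets $D(\epsilon/4)$ ends in $D(\epsilon)$. The image of $\overline{D(A)}$ misses the ray $\{\theta=0,\ s\geq\epsilon/4\}$. Compose with an element of $\Ham(D(\epsilon))$ which stretches this ray onto $\R_{\geq0}$. Finally apply the area-preserving map $(s,\tau)\mapsto(\ell s,(\tau+j-1)/\ell)$ of $\C\setminus\R_{\geq0}$.
\end{proof}

Write $\C^n=Y\times\C$, with points $(\xi,s,\theta)$. Let $H$ be a $1$-periodic Hamiltonian on $Y$ with complete flow. Its suspension
$$S_H(\xi,s,\theta)=\big(\phi_H^{-\theta}\xi,\ s+H(\phi_H^{-\theta}\xi,-\theta),\ \theta\big)$$
is a symplectomorphism of $Y\times\R^2$. If $\phi_H^1=\phi_K^1$, then $S_KS_H^{-1}$ descends to $Y\times T^*S^1$. For every $A$ it maps
\begin{equation}\label{eq-gauge}
\{s=A+H(\xi,\tau)\}\quad\text{onto}\quad\{s=A+K(\xi,\tau)\}.
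\end{equation}
When $A+H>0$, put $\Delta(A,H)=\{s\leq A+H(\xi,\tau)\}\subset Y\times\C$.

Fix a bump function $\varrho$ on $(0,1)$ with $0\leq\varrho\leq2$ and $\int\varrho=1$. The {\it concatenation} of functions $F_1,\ldots,F_\ell$ on $Y$ is the Hamiltonian equal to $\ell\varrho(\ell t-j+1)F_j$ for $t\in[(j-1)/\ell,j/\ell]$.

\begin{lemma}\label{lem-pants}
Let $0\leq\chi\in C_c^\infty(Y)$. Let $K^\lambda$, $\lambda\in[0,1]$, be a smooth family of $1$-periodic Hamiltonians on $Y$ with the same time-one map, where $K^0$ is the concatenation of $F_1,\ldots,F_\ell$. Assume that all $F_j$ and $K^\lambda$ have complete flows, commute with $\chi$, vanish near a common point, and satisfy $2|F_j|\leq b$ and $|K^\lambda|\leq b$. Let $F_*$ be a function on $Y$ with $K^1\leq F_*$.

Let $\alpha$ be a smooth non-increasing function which equals $1$ on $(-\infty,A_0]$ and $0$ on $[A_1,\infty)$, where $A_0\geq b+1$. Then
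$$\big(\chi\,\alpha(s-F_1),\ldots,\chi\,\alpha(s-F_\ell)\big)\prec\big(\chi\,\alpha((s-F_*)/\ell)\big),$$
provided $U$ contains $\supp\chi\times\overline{D(\ell(A_1+b+1))}$ and the support of the function on the right.
\end{lemma}

\begin{proof}
The maps $S_{K^\lambda}S_{K^0}^{-1}$ form a symplectic isotopy of $Y\times T^*S^1$ which preserves $\chi$. It fixes an essential circle, so it is Hamiltonian. Cut it off near $s=0$ and for large $s$, and then outside a neighborhood of $\supp\chi$. By \eqref{eq-gauge} we get $\Psi_0\in\Ham(U)$ which preserves $\chi$ and, over $\supp\chi$, maps $\Delta(A,K^0)$ onto $\Delta(A,K^1)$ for all $A\in[\ell A_0,\ell(A_1+\frac12)]$.

In the same way, the linear homotopy from $F_j$ to $\varrho(t)F_j$ gives a map $\Psi_j$ taking $\Delta(A,F_j)$ onto $\Delta(A,\varrho F_j)$ for $A\in[A_0,A_1]$. For small $\epsilon$, Lemma~\ref{lem-slit} shows that $\id\times\iota_j$ maps $\Delta(A,\varrho F_j)$ into $\Delta(\ell(A+\epsilon),K^0)$.

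Extend $\psi_j=\Psi_0\circ(\id\times\iota_j)\circ\Psi_j$ to an element of $\Ham(U)$. Over $\supp\chi$ the sets $\psi_j\Delta(A_1,F_j)$ are disjoint, and
$$\psi_j\Delta(A,F_j)\subset\Delta(\ell(A+\epsilon),F_*)\qquad\text{for all }A\in[A_0,A_1].$$
So the functions $(\chi\alpha(s-F_j))\circ\psi_j^{-1}$ have disjoint supports, and their sum is at most $\chi\alpha((s-F_*)/\ell)+O(\epsilon)$.
\end{proof}

The last ingredient is Chekanov's move \cite{Che}; cf.\ \cite{Bre}.

\begin{lemma}\label{lem-chek}
Let $(x_1,x_2,s)$ be the actions on $\C^3$. On any compact subset of $\{s>x_1\}$, some element of $\Ham(\C^3)$ covers the map
$$(x_1,x_2,s)\mapsto(x_1,x_2,s+x_2-x_1).$$
\end{lemma}

\begin{proof}
The map $\Lambda(z_1,z_2,s,\theta)=(e^{2\pi i\theta}z_1,z_2,s-x_1,\theta)$ is a symplectomorphism of $\C^2\times T^*S^1$. Let $r_\lambda$ be a path in $U(2)$ from the identity to the transposition of coordinates. The Hamiltonian isotopy $\Lambda^{-1}r_\lambda\Lambda$ preserves $s-x_1$, so the trace of our set stays in $\{s>0\}$. Its end map covers $(x_1,x_2,s)\mapsto(x_2,x_1,s-x_1+x_2)$. Follow it by $r_1$ and cut off.
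\end{proof}

\section{Vanishing of the deficit}\label{sec-deficit}

\subsection{Choice of the dimension}\label{subsec-const}

Fix $f^\circ\in C_c^\infty([0,1))$ with $f^\circ=-1$ on $[0,\frac14]$ and $\int f^\circ=0$. We regard it as a radial Hamiltonian on $D(1)$.

Choose a radial $u$ and $\sigma\in\Ham(D(1))$ with $[\phi_u^1,\sigma]\neq\id$. By Banyaga's theorem, the inverse of $\phi^1_{f^\circ}$ is a product of conjugates of $[\phi^1_u,\sigma]^{\pm1}$. Each of these factors is the product of a conjugate of $\phi^1_u$ and a conjugate of $\phi^1_{-u}$. Hence there are $\ell\geq2$, radial functions $f_1^\circ,\ldots,f_\ell^\circ$ and $\sigma_j^\circ\in\Ham(D(1))$ with
\begin{equation}\label{eq-rel}
\sum_jf_j^\circ=f^\circ,\qquad \phi^1_{f_\ell^\circ\circ\sigma_\ell^\circ}\cdots\phi^1_{f_1^\circ\circ\sigma_1^\circ}=\id.
\end{equation}
Put
$$m=40\ell+1,\qquad n_0=m+4.$$
In this section and the next we work in $\C^{m+3}$, with actions
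$$x=(x_1,x_2),\qquad s=y_0,\qquad y=(y_1,\ldots,y_m).$$
The variable $x$ ranges over $\Sigma=[0,1)\times(2,3)$. Its only role is to supply the period $p=x_2-x_1\in(1,3)$. We fix the following data, in this order.

\begin{itemize}
\item A number $R\geq\max(10,\,6\int|(f^\circ)''|)$. Dilate \eqref{eq-rel} to $D(R)$. We get $f(s)=Rf^\circ(s/R)$ and corresponding $f_j$, $\sigma_j$. Then
\begin{equation}\label{eq-f}
\int f=0,\qquad\int f'=R,\qquad\int|f''|\leq R/6,\qquad f'=0\text{ on }[0,2].
\end{equation}
Put $F_j(y)=\sum_{i=1}^mf_j(y_i)$.

\item A null-homotopy in $\Ham(D(R))$ of the loop obtained by concatenating the $f_j\circ\sigma_j$, through based loops which are stationary near their end points. Apply it simultaneously in all $m$ factors. Let $b\geq1$ bound the absolute values of the resulting Hamiltonians and of the $2F_j$.

\item A function $\alpha$ as in Lemma~\ref{lem-pants}, with $A_0=b+3$ and $\int|\alpha''|\leq1/3$. In particular $|\alpha'|\leq1$.

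\item A function $\beta\in C_c^\infty([0,2R))$ with $0\leq\beta\leq1$ and $\beta=1$ on $[0,R]$.

\item A number $L>3+\max(10R,\ \ell(A_1+b+1))$. Put $\Omega=\Sigma\times[0,L)^{m+1}$.

\item A ball $U$ containing all points whose actions are at most $10L$. We require it to contain also the support of one cut-off of the isotopy of Lemma~\ref{lem-chek}, valid on the points of $\Omega$ with $s>1$. Such a cut-off exists after replacing $1$ by $3/2$ in the last inequality, and we use it only for $s>3/2$. Then we fix $V$ and $e$ as in Section~\ref{sec-prel}.
\end{itemize}

\begin{prop}\label{prop-key}
There is $C_0<\infty$ such that $\hat h(w)\leq C_0$ for every toric function $w(x,s,y)$ with the following three properties: its support is a compact subset of $\Sigma\times[0,L-3)\times[0,R)^m$; it is independent of $s$ for $s\leq2$; and $\int_0^\infty w(x,s,y)\,ds=0$ for all $x,y$.
\end{prop}

The proof occupies the rest of this section.

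\subsection{A cone of bounded flows}

Consider the following families in $C_c^\infty(\Omega)$. For a function $u$, write $\hat u(x,s,y)=u(x,s/2,y)$.
\begin{itemize}
\item[(C0)] Non-positive functions.
\item[(C1)] For each transposition $\pi$ of $y_0,\ldots,y_m$, the functions $u-u\circ\pi$.
\item[(C2)] The functions $u(x,s,y)-u(x,s-p,y)$, with $u$ supported in $\{3/2<s<L-3\}$.
\item[(C3)] The functions $2u-\hat u$, where $u\geq0$ is non-increasing in $s$ and supported in $\{s<L/2\}$.
\item[(C4)] The functions $(\beta(y_1/5)-2\beta(y_1))(2u-\hat u)$, where $u$ is as in (C3), but is a function of the variables other than $y_1$.
\item[(C5)] The functions
$$\chi(x)\,\beta(y_1)\cdots\beta(y_m)\Big(\sum_{j=1}^\ell\alpha(s-F_j(y))-\alpha(s/\ell)\Big),\qquad0\leq\chi\in C_c^\infty(\Sigma).$$
\end{itemize}
These are finitely many convex cones. Let $\mathcal C$ be the uniform closure of their sum.

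\begin{lemma}\label{lem-cone}
The functional $\hat h$ is bounded on $\mathcal C\cap C_c^\infty(\Omega)$.
\end{lemma}

\begin{proof}
By subadditivity and lower semi-continuity, it suffices to bound $\hat h$ on each family. It vanishes on (C0). In (C1) and (C2) the two terms are conjugate in $\Ham(U)$, by a cut-off unitary map and by Lemma~\ref{lem-chek} respectively. So \eqref{eq-dom} applies.

Lemma~\ref{lem-slit}, applied with two embeddings, gives maps $\psi_1,\psi_2$ acting on the $s$-plane such that the functions $u\circ\psi_i$ have disjoint supports and
\begin{equation}\label{eq-double}
u\circ\psi_1+u\circ\psi_2\leq\hat u+\epsilon.
\end{equation}
Thus $(u,u)\prec(\hat u)$, which settles (C3).

For (C4), move two copies $\beta_1,\beta_2$ of $\beta(y_1)$ to disjoint discs inside $D(5R)$. Multiply \eqref{eq-double} by the non-negative function $\beta(y_1/5)-\beta_1-\beta_2$ and expand. The six terms on the left pairwise commute, and so do the three terms on the right. Again \eqref{eq-dom} applies.

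For (C5), apply Lemma~\ref{lem-pants} to the Hamiltonians $F_j\circ(\sigma_j\times\cdots\times\sigma_j)$, with the chosen null-homotopy and $F_*=0$. The function $\chi(x)\prod\beta(y_i)$ is preserved by all the maps involved, since $\beta=1$ on $D(R)$.
\end{proof}

It remains to show that every $w$ as in Proposition~\ref{prop-key} belongs to $\mathcal C$. We argue by duality, in the spirit of Bavard's theorem and its variant for conjugation-invariant norms \cite{Kaw}. By the Hahn--Banach and Riesz theorems, it is enough to prove that $\int w\,d\nu=0$ for every finite measure $\nu$ on $\Omega$ which is non-positive on $\mathcal C$. By (C0), such a measure is positive.

Disintegrate $\nu$ over $x\in\Sigma$. Each family is stable under multiplication by non-negative functions of $x$. Using countable dense sets of test functions, we see that almost every conditional measure satisfies the same inequalities with $x$ frozen. So from now on $p\in(1,3)$ is fixed, and $\nu$ is a finite positive measure on $[0,L)^{m+1}$ which is non-positive on the functions (C1)--(C5). In particular, $\nu$ is symmetric, and it is $p$-periodic in each variable on $(3/2,L-3)$.

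\subsection{The deficit of a measure}

Put $\delta=p^{-1}\mathbf 1_{(2,2+p]}$. Define measures in the variable $y$ by
$$N_s(g)=\nu(\mathbf 1_{[0,s]}\otimes g),\qquad\mathsf D(g)=\nu(\delta\otimes g),\qquad E_s=s\,\mathsf D-N_s.$$
Thus $N_s$ is a counting function, $\mathsf D$ is its density, and $E_s$ is its deficit. The deficit is $p$-periodic in $s\in[2,L-3)$. Denote its mean by
$$\eta=\frac1p\int_2^{2+p}E_s\,ds.$$
By Fubini's theorem, every smooth $u(s,y)$ with compact support satisfies
\begin{equation}\label{eq-parts}
\int u\,d\nu=\mathsf D\Big(\int_0^\infty u\,ds\Big)+\int_0^\infty E_s(\partial_su)\,ds.
\end{equation}
Write $B=\beta^{\otimes m}$ and $B'=\beta^{\otimes(m-1)}$, and put
$$q=\eta(\delta\otimes B').$$

\medskip\noindent{\sc Step 1: the deficit is non-negative.} Let $g\geq0$ be a test function of $y$. Approximating $\mathbf 1_{[0,s]}$ in (C3), we get $N_{2s}(g)\geq2N_s(g)$. Equivalently, $E_{2s}(g)\leq2E_s(g)$. Let $c$ be the infimum of $E_s(g)$ over $s\in[2,2+p]$. It is finite, and periodicity gives $c\leq2c$. Hence $c\geq0$. So $E_s$ is a positive measure for $s\in[2,L-3)$, and so is $\eta$.

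By (C4), the same argument applies to $g=(\beta(\cdot/5)-2\beta)\otimes B'$. Since $\eta$ is $p$-periodic in $y_1$, we obtain
\begin{equation}\label{eq-cost}
\eta(B)\leq\eta\big((\beta(\cdot/5)-\beta)\otimes B'\big)\leq\eta(\mathbf 1_{(R,10R]}\otimes B')\leq(9R+3)q\leq10Rq.
\end{equation}

We also record an averaging estimate. Any $v\in C_c^\infty(\R)$ satisfies
$$\Big|p\sum_kv(s+kp)-\int v\Big|\leq p\int|v'|.$$
Since $E_s$ is positive and periodic, for smooth $v(s,y)$ supported in $\{2\leq s<L-3\}$ this gives
\begin{equation}\label{eq-av}
\Big|\int E_s(v)\,ds-\eta\Big(\int v\,ds\Big)\Big|\leq3\,\eta\Big(\int|\partial_sv|\,ds\Big).
\end{equation}
No smoothness in $y$ is needed for \eqref{eq-parts} or \eqref{eq-av}.

\medskip\noindent{\sc Step 2: an upper bound.} Put $\bar A=\int_0^\infty\alpha$. By \eqref{eq-parts}, \eqref{eq-av} and $\int|\alpha''|\leq1/3$,
$$\int B\,\alpha(s-F_j)\,d\nu\geq\bar A\,\mathsf D(B)+\mathsf D(BF_j)-2\eta(B).$$
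Since $E_s\geq0$ and $\alpha'\leq0$, formula \eqref{eq-parts} also gives
$$\int B\,\alpha(s/\ell)\,d\nu\leq\ell\bar A\,\mathsf D(B).$$
Now (C5) and \eqref{eq-cost} yield
\begin{equation}\label{eq-upper}
\mathsf D\Big(B\sum_jF_j\Big)\leq2\ell\,\eta(B)\leq20\,\ell Rq.
\end{equation}

\medskip\noindent{\sc Step 3: a lower bound.} We have $\sum_jF_j=\sum_{i=1}^mf(y_i)$ and $f\beta=f$. By the symmetry of $\nu$,
$$\mathsf D\Big(B\sum_jF_j\Big)=m\,\nu(\delta\otimes f\otimes B')=m\,\nu(f\otimes\delta\otimes B').$$
By \eqref{eq-parts}, \eqref{eq-f} and \eqref{eq-av},
$$\nu(f\otimes\delta\otimes B')=\int f'(s)\,E_s(\delta\otimes B')\,ds\geq\Big(R-3\cdot\frac R6\Big)q=\frac{Rq}2.$$

Comparing with \eqref{eq-upper}, we get $mq\leq40\,\ell q$. As $m>40\ell$, this forces $q=0$. Then $\eta(B)=0$ by \eqref{eq-cost}. Hence $E_s$ vanishes on $[0,R]^m$ for almost every $s\in[2,L-3)$.

For $w$ as in Proposition~\ref{prop-key}, both terms on the right of \eqref{eq-parts} are therefore zero. So $w\in\mathcal C$, and the proposition follows from Lemma~\ref{lem-cone}.\qed

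\section{Poisson brackets and packings}\label{sec-pack}

\subsection{Replacing a function by its average}

Fix a toric function $\chi(x,y)$ with values in $[0,1]$ and with compact support in $\Sigma\times[0,R)^m$. We require that it is independent of $y_1$ for $y_1\leq4$, and that it equals $1$ on the product of an open rectangle in $\Sigma$ with $[0,4]^m$.

Let $v$ be a smooth function on the $y_1$-plane with compact support in the annulus $\{1<y_1<2\}$. Denote by $\bar v(y_1)$ its average over the angle. The difference $v-\bar v$ is a Poisson bracket. The next proposition says that, for bounding the height, this bracket can be ignored.

\begin{prop}\label{prop-av}
If $\bar v\leq\epsilon$, where $\epsilon>0$, then for all $T>0$
$$h\big(\phi_{Tv\chi|\alpha'(s)|}\big)\leq12e+C_0+2T\epsilon.$$
\end{prop}

\begin{proof}
Choose $G$ supported in the annulus with $\partial_\theta G=v-\bar v$. Choose a radial function $k$ on the same plane, supported in $\{y_1<3\}$, with $k=y_1$ on the annulus. Then
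$$g:=k\circ\phi_G^\gamma=k-\gamma(v-\bar v)+O(\gamma^2).$$
Fix $\gamma>0$ so small that $g+\gamma v\leq k+2\gamma\epsilon$.

For small $r>0$ we apply Lemma~\ref{lem-pants} to the two Hamiltonians $H_1=r\gamma v$ and $H_2=rg$. To build the required homotopy, consider paths
$$\phi_{H_1+H_2}^{c_0(t)}\,\phi_{H_2}^{c_2(t)}\,\phi_{H_1}^{c_1(t)}.$$
Here $c_1,c_2$ go from $0$ to $1$ and are constant near the end points. The function $c_0$ vanishes at both end points and has the same constant slope near them. Such a path has a periodic Hamiltonian, equal to
$$c_0'(H_1+H_2)+c_2'H_2+c_1'H_1+O(r^2).$$
The concatenation is a path of this form, with $c_0=0$. Interpolate linearly from its triple $(c_0,c_1,c_2)$ to a triple with $c_1=c_2$ and $c_0=t-c_1$. We get a family $K^\lambda=O(r)$ with $K^1=H_1+H_2+O(r^2)$. So for small $r$,
$$K^1\leq F_*:=rk+3r\gamma\epsilon.$$

Put
\begin{gather*}
u_0=\chi\,\alpha(s),\qquad u_1=\chi\,\alpha(s-r\gamma v),\\
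u_2=\chi\,\alpha(s-rk),\qquad w=\chi\,\alpha((s-F_*)/2).
\end{gather*}
Since $g$ is conjugate to $k$, Lemma~\ref{lem-pants} gives $(u_1,u_2)\prec(w)$.

The toric function
$$w'=\chi\cdot\big(\alpha((s-rk)/2)-\alpha(s-rk)-\alpha(s)\big)$$
has $s$-integral $\chi\cdot((2\bar A+rk)-(\bar A+rk)-\bar A)=0$. It satisfies the other assumptions of Proposition~\ref{prop-key} as well, so $\hat h(w')\leq C_0$. Moreover,
$$w-u_2-u_0\leq w'+2r\gamma\epsilon.$$

The functions $w,u_2,u_0$ are toric, and $u_1$ commutes with $u_0$. Hence for every $S>0$,
$$\phi_{S(u_1-u_0)}=\big(\phi_{Su_1}\phi_{Su_2}\phi_{Sw}^{-1}\big)\,\phi_{S(w-u_2-u_0)}.$$
By \eqref{eq-dom} and Lemma~\ref{lem-height}, this path has height at most $12e+C_0+2Sr\gamma\epsilon$. Take $S=T/(r\gamma)$ and let $r\to0$. Then $S(u_1-u_0)$ converges uniformly to $Tv\chi|\alpha'|$, and Lemma~\ref{lem-height}(ii) completes the proof.
\end{proof}

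\subsection{From bounded height to displacement}

The next lemma is an application of the gluing construction of Lalonde and McDuff \cite{LM}.

\begin{lemma}\label{lem-glue}
Let $0\leq H\in C_c^\infty(V)$ satisfy $h(\phi_H)<c$, and let $X\subset\{H>k\}$ be compact. Then $X\times\overline{D(1)}$ is $k$-displaceable in $W=V\times D(2c+3)$.
\end{lemma}

\begin{proof}
Choose a filling of $\phi_H$ whose Hamiltonian is less than $c$. Reparameterize $\lambda$, with speed at most $2$, so that the filling is stationary near $\lambda=0,1$. We get a smooth family of periodic Hamiltonians $K^t\leq2c$ such that $K^0=0$ and $\phi^1_{K^t}=\phi^1_{tH}$.

Use the symplectomorphism \eqref{eq-gauge} to glue
$$\Delta(2,tH)\subset V\times\C\qquad\text{to}\qquad\{2+K^t(\xi,\tau)\leq s<2c+3\}\subset V\times T^*S^1.$$
The second piece lies in a cylinder, so $K^t$ may be arbitrarily negative. We obtain a smooth family of symplectic manifolds $W_t$ with $W_0=W$. Outside a compact set they are all canonically identified with $W$.

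Trivialize this family smoothly, keeping the identification at infinity. Since $H^2_c(W;\R)=0$, Moser's argument makes the trivialization symplectic. This gives a smooth family of symplectic embeddings $j_t:\Delta(2,tH)\to W$, where $j_0$ is the inclusion.

On the simply connected domain $V\times D(2)$ the isotopy $j_t$ is Hamiltonian. So $j_1$ agrees near $X\times\overline{D(1)}$ with an element of $\Ham(W)$. On the other hand, $\overline{D(1)}$ is $k$-displaceable in $D(k+2)$, by a conjugate of a cut-off rotation. Hence $X\times\overline{D(1)}$ is $k$-displaceable in $\{H>k\}\times D(k+2)\subset\Delta(2,H)$. Transport the displacing map by $j_1$ and conjugate.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm-pack}.} Fix a small closed square in the annulus $\{1<y_1<2\}$, and let $\Gamma$ be a finite union of segments and circles in it. In the remaining factors of $\C^{m+3}$ fix a small closed cube $Q'$ and $c'>0$ such that $\chi|\alpha'|>c'$ on the product of the square with $Q'$.

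Given $k$, put $T=k/c'$ and $\epsilon=1/(4T)$. Each circle $\{y_1=\mathrm{const}\}$ meets $\Gamma$ in a finite set. By Dini's theorem there is $v\geq0$ with $v=1$ on $\Gamma$ and $\bar v\leq\epsilon$. By Proposition~\ref{prop-av}, the function $H=Tv\chi|\alpha'|$ satisfies
$$h(\phi_H)<c:=12e+C_0+1.$$
By Lemma~\ref{lem-glue}, the set $\Gamma\times Q'\times\overline{D(1)}$ is $k$-displaceable in $V\times D(2c+3)$. This is a bounded subset of $\C^{n_0}$ which depends neither on $\Gamma$ nor on $k$.

A translation, a permutation of coordinates and a dilation give the theorem for $n=n_0$. For larger $n$, multiply by $I^{2(n-n_0)}$ and cut off.\qed

\section{Hofer's norm and quasi-states}\label{sec-hofer}

\subsection{Thin supports}

The following is the trick of Sikorav \cite{Sik}, in the algebraic form used in \cite{BIP}.

\begin{lemma}\label{lem-sik}
Let $\psi$ be generated by a Hamiltonian $G$ with $|G|\leq E$, supported in a set which is $k$-displaceable in $M$. Then $\psi$ is the product of an element of Hofer norm at most $E/k$ and a commutator in $\Ham(M)$.
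\end{lemma}

\begin{proof}
Subdividing time, write $\psi=g_0g_1\cdots g_{k-1}$. Here each $g_j$ is generated by a Hamiltonian bounded by $E/k$ and supported in the given set. Put $\psi_j=g_j\cdots g_{k-1}$ and $\psi_k=\id$. Let $\sigma$ be the displacing map, and write $g^{(j)}=\sigma^jg\sigma^{-j}$. Elements with different upper indices commute. So for $\Pi=\prod_{j=0}^{k-1}\psi_{j+1}^{(j)}$ we have
$$\psi\,[\sigma,\Pi]=\prod_{j=0}^{k-1}\big(\psi_j\psi_{j+1}^{-1}\big)^{(j)}=\prod_{j=0}^{k-1}g_j^{(j)}.$$
The factors on the right have disjoint supports, so their product has norm at most $E/k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}\label{subsec-main}

Let $Q=I^{2n}$. Let $B$ be the ball of Theorem~\ref{thm-pack}, taken centered at the origin and containing $10Q$.

\begin{prop}\label{prop-comm}
Let $\phi\in\Ham(\operatorname{int}Q)$ satisfy $\Cal(\phi)=0$. Then $\phi$ is a limit, in Hofer's norm on $B$, of products of $3n$ commutators in $\Ham(B)$.
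\end{prop}

\begin{proof}
Let $H$ generate $\phi$, put $E=\max|H|$, and fix $\epsilon>0$. Divide $I^2$ into small equal squares by a grid $\Gamma$. Their products are cells of $Q$, indexed by $J=(j_1,\ldots,j_n)$. Let $c_J(t)$ be the mean of $H_t$ over the cell $J$. We take the grid so fine that $H$ vanishes on all cells meeting $\partial Q$, and that $|H_t-c_J(t)|<\epsilon$ near each cell $J$.

Choose $k>E/\epsilon$. By Theorem~\ref{thm-pack}, there is a compact neighborhood $Z$ of $\Gamma$ such that $Z\times I^{2n-2}$ is $k$-displaceable in $B$.

Let $u_j$ be translates of one function with values in $[0,1]$, each supported in the interior of the $j$-th square and equal to $1$ on the part of that square outside $Z$. Put $u=\sum u_j$. Let $\rho_j$ be a partition of unity on $I^2$, subordinate to small neighborhoods of the squares, with $\rho_j=1$ near $\supp u_j$. Define
$$H^{(0)}=\sum_Jc_J(t)\,\rho_{j_1}(z_1)\cdots\rho_{j_n}(z_n),\qquad H^{(i)}=H^{(0)}\,u(z_1)\cdots u(z_i).$$
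Then $|H-H^{(0)}|\leq\epsilon$ and $|H^{(i)}|\leq E$. The function $H^{(0)}$ is locally independent of $z_l$ near the support of $u(z_l)$. Hence every $H^{(i)}$ commutes with every $u(z_l)$.

The path $\phi_{H^{(i)}}^{-1}\phi_{H^{(i-1)}}$ is generated by
$$\big(H^{(i-1)}(1-u(z_i))\big)\circ\phi^t_{H^{(i)}}.$$
Since the flow preserves $Q$ and $u(z_i)$, this Hamiltonian is supported in $Q\cap\{z_i\in Z\}$. That set is $k$-displaceable in $B$, by a permutation of coordinates. Apply Lemma~\ref{lem-sik} for $i=1,\ldots,n$. We find that $\phi$ is within distance $(n+1)\epsilon$ of the product of $\phi^1_{H^{(n)}}$ and $n$ commutators.

The functions $u_J=u_{j_1}(z_1)\cdots u_{j_n}(z_n)$ have disjoint supports. So $\phi^1_{H^{(n)}}$ is generated by $\sum\bar c_Ju_J$, where $\bar c_J=\int_0^1c_J\,dt$. Since $\Cal(\phi)=0$, we have $\sum\bar c_J=0$. Hence this Hamiltonian is a linear combination of differences $u_J-u_{J'}$ over adjacent cells. Grouping them by direction, we write it as
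$$\sum_{l=1}^{2n}(G_l-G_l\circ T_l).$$
Here $G_l$ is a linear combination of the $u_J$, and $T_l\in\Ham(B)$ is a cut-off translation by one cell. All these functions commute, so $\phi^1_{H^{(n)}}$ is a product of $2n$ commutators.
\end{proof}

Choose a larger ball $B'$ in which $B$ is displaceable with energy $e'$. The computation in Lemma~\ref{lem-height}(iii), due to Eliashberg and Polterovich \cite{ElP}, shows that every commutator in $\Ham(B)$ has norm at most $4e'$ in $B'$. Therefore $\|\phi\|_{B'}\leq12ne'$ for all $\phi$ as in the proposition. Dilations multiply capacities of balls and Hofer norms by the same factor, so Theorem~\ref{thm-main} follows.\qed

\subsection{Proofs of the corollaries}

\noindent{\bf Proof of Corollary~\ref{cor-lsc}.} Take a displaceable Darboux ball $B(Ca)\subset M$ with $Ca\leq\epsilon$. Given $\phi\in\Ham(B(a))$, choose $\psi_j\in\Ham(B(a/j))$ with $\Cal(\psi_j)=-\Cal(\phi)$. Then $\phi\psi_j\to\phi$ uniformly, and $\|\phi\psi_j\|_M\leq\epsilon$ by Theorem~\ref{thm-main}.

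It remains to recall that $\Ham(B(a))$ is Hofer-unbounded in $M$. For a ball this holds because $\Cal$ is Lipschitz. For $\C P^n$ it follows from the Hofer-Lipschitz Calabi quasi-morphism of \cite{EP1}. For $\pi_2(M)=0$ it is a theorem of Ostrover \cite{Ost}.\qed

\medskip\noindent{\bf Proof of Corollary~\ref{cor-weyl}.} (i) Let $c$ be $C^0$-continuous and $\Lambda$-Lipschitz. By the preceding argument, $|c(\phi)-c(\id)|\leq\Lambda Ca$ for all $\phi\in\Ham(B(a))$. This bound passes to pointwise limits, while $\Cal$ is unbounded on $\Ham(B(a))$.

(ii) Put $a_j=4^{-j}a$. Let $\phi_0=\id$, and for $j\geq1$ choose $\phi_j\in\Ham(B(a_j))$ with $\Cal(\phi_j)=1$. For $j\geq1$, Theorem~\ref{thm-main} gives a Hamiltonian generating $\phi_{j+1}\phi_j^{-1}$ which is supported in $B(Ca_j)$. After reparameterizing time, it is $O(a_j)$ in the uniform norm and vanishes near $t=0,1$. For $j=0$ take any Hamiltonian generating $\phi_1$ which vanishes near $t=0,1$.

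Run the $j$-th Hamiltonian during the interval $[1-2^{-j},1-2^{-j-1}]$. Its size becomes $O(2^{-j})$, so the partial concatenations converge uniformly. Their flows also converge uniformly, since the supports shrink to a point. The limit flow ends at $\lim\phi_j=\id$, and the limit Hamiltonian has integral $1$.\qed

\medskip\noindent{\bf Proof of Corollary~\ref{cor-qs}.} (i) After rescaling we may assume that $B(a)\subset\frac12Q$ and $B\subset M$. A quasi-state is $1$-Lipschitz in the uniform norm. If $G$ has $k$-displaceable support, then invariance and quasi-linearity give $|\zeta(G)|\leq\max|G|/k$.

Let $H$ be a smooth autonomous function supported in $\operatorname{int}Q$, with zero integral. Apply to it the construction in the proof of Proposition~\ref{prop-comm}. Now the functions $H^{(i)}$ pairwise commute, so
$$|\zeta(H)-\zeta(H^{(n)})|\leq(n+1)\epsilon.$$
The numbers $\zeta(u_J)$ are all equal, and hence $\zeta(H^{(n)})=\sum c_J\zeta(u_J)=0$. So $\zeta(H)=0$.

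Fix $F_0$ with integral $1$, supported in $\operatorname{int}Q\setminus\frac12Q$. For $F$ supported in $B(a)$, apply the above to $F-(\int F\omega^n)F_0$. We get $\zeta(F)=\zeta(F_0)\int F\omega^n$.

(ii) By Theorem~\ref{thm-main}, the quasi-morphism is bounded on the kernel of $\Cal$ in $\Ham(B(a))$. Being homogeneous, it vanishes there. So it descends to a homogeneous quasi-morphism of the quotient $\R$, that is, to an additive function. This function is Lipschitz, as one sees along a flow with non-zero Calabi invariant. Hence it is linear.\qed

\section{Discussion and further directions}\label{sec-disc}

\subsection{The critical dimension}

Theorem~\ref{thm-main} fails for $n=1$ and holds for $n\geq40\ell+5$, where $\ell$ is the length of a relation \eqref{eq-rel}. We have made no attempt to optimize the constants.

\begin{question}
What is the smallest dimension in which Theorems~\ref{thm-main} and~\ref{thm-pack} hold? Is dimension four rigid at small scales?
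\end{question}

\subsection{Simplicity and recurrence}

On surfaces, the homeomorphisms which are limits of Hofer-bounded sequences form a proper normal subgroup \cite{CHS}. For $n\geq n_0$, the proof of Corollary~\ref{cor-lsc} shows that every $C^0$-limit of elements of $\Ham(B(a))$ is such a limit in $B(Ca)$. So infinite twists in a small ball no longer lie outside this subgroup. This does not decide whether the $C^0$-closure of $\Ham$ is simple.

Similarly, Theorem~\ref{thm-pack} shows that Lagrangian Poincar\'e recurrence for small monotone tori cannot be derived from a bound on packings. However, our displacing map depends on $k$.

\begin{question}
Is there a single compactly supported Hamiltonian diffeomorphism of $\C^n$ all of whose non-zero iterates displace a monotone product torus?
\end{question}

\end{document}
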